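\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand\p{\partial}
\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\Mb{\overline{\mathcal M}}
\newcommand\no[1]{{:}\,#1\,{:}}
\DeclareMathOperator*{\res}{Res}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\End}{End}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}{Remark}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\title{Virasoro constraints in equivariant Gromov--Witten theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Virasoro constraints for the all-genus equivariant descendant potential of a smooth variety with a $\CC^*$-action. The variety may be projective, or projective over a representation without zero weights. The operators are labelled by all integers, form the Witt algebra, and involve only classical data of the action. They are obtained by quantizing Seidel's shift operator composed with a M\"obius transformation of the loop parameter. We prove the constraints whenever the components of the fixed locus satisfy the ordinary Virasoro conjecture, in particular for all actions with isolated fixed points. When an ample line bundle has distinct weights at these points, the constraints determine the whole theory from the two-point function in genus zero. The Eguchi--Hori--Xiong constraints and the constraints for triple Hodge integrals are the special cases of the trivial action and of $\CC^3$.
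\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Virasoro constraints and Hodge integrals}

The Virasoro conjecture of Eguchi, Hori, Xiong and Katz \cite{EHX,Ge} assigns to a smooth projective variety a sequence of differential operators which should annihilate its descendant potential. The operators are built from classical cohomology alone, yet they constrain the invariants of every genus and degree. The conjecture is a theorem for the point \cite{Ko}, for curves \cite{OP}, for varieties with semisimple quantum cohomology \cite{Gi2,Te}, and for toric bundles over all of these \cite{CGT}. A proof in general has recently been proposed in \cite{LW}. Its authors state that they have not yet verified it, and we do not use it.

The operators come from the grading of the theory. As noted in \cite{CGT}, this grading is not available in equivariant Gromov--Witten theory, because the equivariant parameter $\lambda$ has non-zero degree. The obstruction is real: already for the equivariant projective line, no operator of positive order of the Eguchi--Hori--Xiong type annihilates the potential, see Proposition \ref{nogo}.

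Still, some equivariant theories do have Virasoro constraints. Triple Hodge integrals with the Calabi--Yau condition are the equivariant invariants of $\CC^3$. Alexandrov \cite{A} found a complete system of constraints for them, and another version underlies the Hodge--GUE and Hodge--FVH correspondences \cite{DLYZ,LYZZ,LYZZ2}. In these examples all contributing curves lie in the fixed locus, so the constraints are conjugates of the non-equivariant ones; see also \cite{Wa}. The problem is what happens when the torus moves compact curves, as it does for projective spaces, flag varieties and Hilbert schemes.

\subsection{Shift operators and equivariant constraints}

In this paper we solve this problem. To show the answer, let $\CC^*$ act on an $n$-dimensional variety $X$ with isolated fixed points $F$, and let $w_1,\dots,w_n$ be the tangent weights at $F$. For an integer $m$ put $a=1-mz$ and
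\begin{equation}\label{intro}
(S_mf)_F(z)=Q^{m\sigma_F}\;a^{\frac{n-1}{2}-\frac az\sum_iw_i}\;
\prod_{i=1}^n\frac{\prod_{c\le0}(w_i-cz)}{\prod_{c\le mw_i}(w_i-cz)}\;f_F\!\left(\frac za\right),
\end{equation}
where $\sigma_F$ is the equivariant curve class defined by $F$. The operator $\widehat L_m$ is a quantization of $z^{-1}S_m$, in which the usual residue is replaced by an integral around the segment $1/z\in[0,m]$. Theorem \ref{T1} states that
\[
\widehat L_m\cdot Z_X=0,\qquad [\widehat L_m,\widehat L_k]=(m-k)\widehat L_{m+k},\qquad m,k\in\ZZ,
\]
where $Z_X$ is the equivariant descendant potential in all genera.

We make no positivity assumption, and one-dimensional orbits need not be isolated. The theorem also allows fixed components of any dimension, provided that they satisfy the ordinary Virasoro conjecture. For the trivial action our constraints are equivalent to that conjecture, so this hypothesis cannot be removed without proving it. In Theorem \ref{T2} we show that, for a large class of actions with isolated fixed points, the constraints give a recursion in the Euler characteristic which determines $Z_X$ from the genus zero two-point function.

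The product in \eqref{intro} is the classical part of the shift operator $\lambda\mapsto\lambda-mz$ of \cite{Se,OP2,BMO,Ir}. Iritani \cite{Ir} observed that this operator gives a vector field tangent to Givental's genus zero cone. It is not linear over $\CC[\lambda]$, so Givental's quantization does not apply to it. We compose it with the rescaling which returns $\lambda$ to its initial value. The key fact, Lemma \ref{key}, is that on every fixed component this composition is conjugate, up to a constant factor, to the exponential of the operator which generates the Eguchi--Hori--Xiong constraints.

Apart from shift operators, the proof uses quantum Riemann--Roch \cite{CG}, virtual localization \cite{GP}, and Givental's method of treating edges as inputs at vertices \cite{Gi1,Gi2}. For Hodge integrals, exponential combinations of Virasoro operators were introduced in \cite{DLYZ}.

Constraints of a different nature are known for the ancestor potential of any semisimple cohomological field theory \cite{Gi2,A2}, and for topological recursion \cite{GZ}. Their coefficients involve the $R$-matrix or the spectral curve. The operators $\widehat L_m$ contain no Gromov--Witten invariants and do not require semisimplicity.

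\subsection{Calabi--Yau reduction}

If $n$ is odd and the action preserves a volume form, the coefficient in \eqref{intro} is a rational function. The integral then becomes a finite sum of residues of Sugawara type, see Corollary \ref{CY}. For $\CC^3$ this recovers the constraints for triple Hodge integrals. For toric Calabi--Yau threefolds these equations should be compared with the loop equations on the mirror curve \cite{EO,FLZ}, but they need neither a toric structure nor a mirror curve.

\subsection*{Organization of the paper}

Section \ref{S1} fixes the notation. Section \ref{S2} defines the operators and relates them to those of Eguchi, Hori and Xiong. The action of $\widehat L_m$ on the potential is a sum of residues. We compute the residue at $z=0$ in Section \ref{S3}, and show that all other residues vanish in Section \ref{S4}. Sections \ref{S5} and \ref{S6} treat the recursion and the Calabi--Yau case. Appendix \ref{AA} works out the projective line.

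\section{Equivariant potentials and the Virasoro conjecture}\label{S1}

\subsection{Intersection numbers}

Let $T=\CC^*$ act on a smooth connected complex variety $X$ of dimension $n$. Throughout the paper we assume that
\begin{equation}\label{hyp}
\text{there is an equivariant projective morphism } X\to V,\qquad V^T=0,
\end{equation}
where $V$ is a finite-dimensional representation. For projective $X$ one takes $V=0$. Semi-projective toric varieties with a torus fixed point also satisfy \eqref{hyp}, for a generic one-parameter subgroup.

The components $F$ of $X^T$ are smooth and projective. Write the equivariant Chern roots of the normal bundle $N_F$ as $w_i\lambda+x_i$, with $w_i\in\ZZ\setminus\{0\}$. The invariants are homogeneous, so we set $\lambda=1$ unless stated otherwise. Put
\[
v_i=w_i+x_i,\qquad \Eu(N_F)=\prod_iv_i,\qquad |w_F|=\sum_iw_i,\qquad \xi_F=\prod_i\left(\frac{e}{w_i}\right)^{w_i}.
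\]
The state space and its pairing are
\[
H=\bigoplus_FH^*(F,\CC),\qquad(\gamma,\gamma')=\sum_F(\gamma,\gamma')_F,\qquad(\gamma,\gamma')_F=\int_F\frac{\gamma\gamma'}{\Eu(N_F)}.
\]
Let $\phi_\nu$ and $\phi^\nu$ be dual bases. Odd classes are allowed, and Koszul signs are understood. The operator $\mathsf p$ acts on $H^{p,q}(F)$ as multiplication by $p$.

A point of $F$ defines a class $\sigma_F\in H_2^T(X,\ZZ)$. Its pairing with an equivariant line bundle is the weight of this bundle on $F$. We regard $H_2(X,\ZZ)$ as a subgroup of $H_2^T(X,\ZZ)$. The differences $\sigma_F-\sigma_{F'}$ belong to this subgroup.

The equivariant invariants
\[
\langle\gamma_1\psi^{j_1},\dots,\gamma_k\psi^{j_k}\rangle_{g,k}=\sum_\beta Q^\beta\int_{[\Mb_{g,k}(X,\beta)]^{\rm vir}}\prod_i\psi_i^{j_i}\,{\rm ev}_i^*\gamma_i
\]
are defined by virtual localization \cite{GP}. With $t(z)=\sum_{j\ge0}t_j^\nu\phi_\nu z^j$, the descendant potential is
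\[
Z_X=\exp\left(\sum_{g,k}\frac{\hbar^{2g-2}}{k!}\langle t(\psi),\dots,t(\psi)\rangle_{g,k}\right).
\]
All statements about generating series, including rationality and holomorphy, refer to their coefficients in $Q$, $\hbar$ and $t$.

We also use the correlation functions
\[
W_{g,k}(z_1,\dots,z_k)=\sum\left\langle\frac{\phi_{\nu_1}}{-z_1-\psi},\dots,\frac{\phi_{\nu_k}}{-z_k-\psi}\right\rangle_{g,k}\phi^{\nu_1}\otimes\dots\otimes\phi^{\nu_k}.
\]
On each fixed component of the moduli space, $\psi_i$ is the sum of a rational number and a nilpotent class. Hence the $W_{g,k}$, initially series in $1/z_i$, are rational functions.

\subsection{Bosonic field}

Consider the $H$-valued field
\[
\widehat f(z)=t(z)-z+\hbar^2\sum_{j\ge0}\sum_\nu(-z)^{-j-1}\phi^\nu\frac{\p}{\p t_j^\nu}.
\]
Normal ordering puts the derivatives to the right. Then
\begin{equation}\label{JK}
Z_X^{-1}\no{\widehat f(z_1)\otimes\widehat f(z_2)}Z_X=\mathcal J(z_1)\otimes\mathcal J(z_2)+\mathcal K(z_1,z_2),
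\end{equation}
where
\begin{align*}
\mathcal J(z)&=t(z)-z+\sum\frac{\hbar^{2g}}{k!}\left\langle\frac{\phi_\nu}{-z-\psi},t,\dots,t\right\rangle_{g,k+1}\phi^\nu,\\
\mathcal K(z_1,z_2)&=\sum\frac{\hbar^{2g+2}}{k!}\left\langle\frac{\phi_\nu}{-z_1-\psi},\frac{\phi_{\nu'}}{-z_2-\psi},t,\dots,t\right\rangle_{g,k+2}\phi^\nu\otimes\phi^{\nu'}.
\end{align*}
These are again rational functions.

For an operator $\ell$ which is infinitesimally symplectic with respect to the form $\res_{z=0}(f(-z),g(z))\,dz$, we put
\begin{equation}\label{quant}
\widehat\ell=\frac1{2\hbar^2}[z^{-1}]\no{\bigl(\widehat f(-z),\ell\widehat f(z)\bigr)}.
\end{equation}
Up to sign, this is Givental's quantization \cite{Gi2}.

\subsection{Virasoro conjecture}

Let $F$ be a smooth projective variety of dimension $d$, and let $Z_F$ be its ordinary descendant potential. In this subsection the pairing is $\int_F\gamma\gamma'$. Put
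\[
D_F=z^2\frac{\p}{\p z}+\left(\mathsf p+\frac{1-d}2\right)z+c_1(F),\qquad
b_F=\frac1{48}\int_F\bigl((3-d)c_d-2c_1c_{d-1}\bigr).
\]
The operators $\ell_k=z^{-1}D_F^{k+1}$, $k\ge-1$, are infinitesimally symplectic. The operators $\widehat{\mathcal L}_k=\widehat\ell_k+\delta_{k,0}b_F$ satisfy
\begin{equation}\label{EHXc}
[\widehat{\mathcal L}_j,\widehat{\mathcal L}_k]=(j-k)\widehat{\mathcal L}_{j+k},
\end{equation}
see \cite{Ge,Gi2,CGT}. We say that $F$ {\em satisfies the Virasoro conjecture} if $\widehat{\mathcal L}_k\cdot Z_F=0$ for all $k\ge-1$.

\section{Equivariant Virasoro operators}\label{S2}

In this section we define the operators and identify their expansions at $z=0$.

\subsection{Rescaled shift operators}

For $m\in\ZZ$ put
\[
a=1-mz,\qquad U_m=\{z\in\CC:\ a\notin(-\infty,0]\}.
\]
On $U_m$ we use the principal branch of $\log a$. Define
\begin{equation}\label{K}
\Pi_m^F(z)=\prod_i\frac{\prod_{c\le0}(v_i-cz)}{\prod_{c\le mw_i}(v_i-cz)},\qquad
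K_m^F(z)=\Pi_m^F(z)\;a^{-\left(c_1(X)|_F+a|w_F|\right)/z}\;a^{\frac{n-1}2-\mathsf p}.
\end{equation}
Here $c$ runs over the integers, all but finitely many factors cancel, and $c_1(X)|_F$ is the non-equivariant class.

A pole of $\Pi_m^F$ has the form $z=w_i/c$ with $1\le c\le mw_i$. It satisfies $mz\ge1$ and so lies outside $U_m$. Since $(\log a)/z$ is regular at the origin, $K_m^F$ is a holomorphic function on $U_m$ with values in $\End H^*(F)$. Put
\[
(S_m^Ff)(z)=K_m^F(z)f(z/a),\qquad S_m=\bigoplus_FQ^{m\sigma_F}S_m^F,\qquad
C_m^F=\xi_F^m\left(mb_F-\frac{\chi(F)}{24}\sum_i\frac1{w_i}\right).
\]

\begin{definition}
For $m\in\ZZ$ the equivariant Virasoro operator is
\begin{equation}\label{L}
\widehat L_m=\frac1{2\hbar^2}\sum_{z_0\in U_m}\res_{z=z_0}\no{\bigl(\widehat f(-z),S_m\widehat f(z)\bigr)}\frac{dz}z+\sum_FQ^{m\sigma_F}C_m^F.
\end{equation}
\end{definition}

The fields are applied first, and the residues are taken afterwards. More precisely, for a function $B(z_1,z_2)$ with values in $H\otimes H$, let $\{B\}_m(z)$ be obtained from $B(-z,z/a)$ by applying $\bigoplus_FQ^{m\sigma_F}K_m^F(z)$ to the second factor and pairing the two factors. Then
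\begin{equation}\label{LZ}
Z_X^{-1}\widehat L_m\cdot Z_X=\frac1{2\hbar^2}\sum_{z_0\in U_m}\res_{z=z_0}\{\mathcal J\otimes\mathcal J+\mathcal K\}_m\frac{dz}z+\sum_FQ^{m\sigma_F}C_m^F.
\end{equation}
Each coefficient has finitely many poles. In the coordinate $s=1/z$, the sum of residues is
\begin{equation}\label{contour}
\frac1{2\pi i}\oint\{\mathcal J\otimes\mathcal J+\mathcal K\}_m\frac{ds}s,
\end{equation}
taken over a counterclockwise loop close to the segment joining $0$ and $m$.

The operators $\widehat L_m$ also act on polynomials in $t$. There only $z_0=0$ contributes, and the result is again a polynomial.

For $m=0$ we get
\begin{equation}\label{string}
\widehat L_0=\frac{(t_0,t_0)}{2\hbar^2}+\sum_{j,\nu}t^\nu_{j+1}\frac\p{\p t^\nu_j}-\frac\p{\p t_0^{\mathbf 1}}-\sum_F\frac{\chi(F)}{24}\sum_i\frac1{w_i},
\end{equation}
where $\p/\p t_0^{\mathbf 1}$ is the derivative along the unit. The constant is the degree zero part of $\langle1\rangle_{1,1}$, see \eqref{genus1} below. Thus $\widehat L_0$ is the string operator.

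\subsection{Conjugation by the Gamma function}

Consider the Stirling series
\[
\Phi(v,z)=-\frac{v\log v-v}z+\frac12\log v-\sum_{k\ge1}\frac{B_{2k}}{2k(2k-1)}\left(\frac zv\right)^{2k-1}.
\]
It satisfies
\begin{equation}\label{Phi}
\Phi(v-z,z)=\Phi(v,z)+\log(v-z),\qquad
\Phi\left(\frac va,\frac za\right)=\Phi(v,z)+\left(\frac vz-\frac12\right)\log a.
\end{equation}
The first identity holds because $\Phi=-(e^{z\p_v}-1)^{-1}\log v$, and the second is immediate. Choose values of $\log w_i$, the same for equal weights, and put
\begin{equation}\label{Delta}
\Delta_F(z)=\prod_i\exp\left(\Phi(w_i+x_i,z)+\frac{w_i\log w_i-w_i}z\right).
\end{equation}
The coefficient of $1/z$ in the exponent is nilpotent, so $\Delta_F\in H^*(F)(\!(z)\!)$. We have $\Delta_F(-z)\Delta_F(z)=\Eu(N_F)$. Hence $\Delta_F$ identifies the symplectic form defined by $\int_F\gamma\gamma'$ with the one defined by $(\gamma,\gamma')_F$.

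The operator $D_F^k$ raises the order in $z$ by at least $k-\dim F$. Therefore $e^{mD_F}$ is well defined on $H^*(F)(\!(z)\!)$.

\begin{lemma}\label{key}
As operators on $H^*(F)(\!(z)\!)$,
\[
S_m^F=\xi_F^m\,\Delta_F\,e^{mD_F}\,\Delta_F^{-1}.
\]
In particular, $z^{-1}S_m^F$ is infinitesimally symplectic.
\end{lemma}

\begin{proof}
Put $d=\dim F$, $\rho=c_1(F)$ and $\mathsf b=\mathsf p+(1-d)/2$. Since $[\mathsf b,\rho]=\rho$, we have
\[
D_F=z^{-\mathsf b}z^{-\rho}\,(z^2\p_z)\,z^\rho z^{\mathsf b}.
\]
The time $m$ flow of $z^2\p_z$ is $z\mapsto z/a$. Thus
\[
(e^{mD_F}f)(z)=a^{-\rho/z}a^{-\mathsf b}f(z/a).
\]
Moving $\Delta_F^{-1}$ to the left through this operator replaces $z$ by $z/a$ and each $x_i$ by $x_i/a$. Now $w+x/a=(v-mwz)/a$ for $v=w+x$, so \eqref{Phi} gives
\[
\Phi(v,z)-\Phi\left(w+\frac xa,\frac za\right)=\log\frac{\prod_{c\le0}(v-cz)}{\prod_{c\le mw}(v-cz)}-\left(\frac{x+aw}z-\frac12\right)\log a.
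\]
Since $1/z-a/z=m$, the remaining terms in \eqref{Delta} contribute $\prod_i(w_i/e)^{mw_i}=\xi_F^{-m}$. Taking the product over the $n-d$ Chern roots, we obtain
\[
(\Delta_Fe^{mD_F}\Delta_F^{-1}f)(z)=\xi_F^{-m}\,\Pi_m^F\,a^{-(c_1(N_F)+a|w_F|)/z}\,a^{\frac{n-d}2}\,a^{-\rho/z}a^{-\mathsf b}f(z/a).
\]
This agrees with \eqref{K}, because $c_1(N_F)+\rho=c_1(X)|_F$ and $\frac{n-d}2-\mathsf b=\frac{n-1}2-\mathsf p$.
\end{proof}

Note that $\dim F$ and $c_1(F)$ have disappeared from the powers of $a$. This will allow the contributions of different fixed components to cancel.

\section{Localization and the residue at the origin}\label{S3}

\subsection{Constraints for a fixed component}

Let $Z_F^{\rm tw}$ be the potential of $F$ twisted by the inverse equivariant Euler class of $R\pi_*f^*N_F$. For a point it is the generating function of Hodge integrals with $n$ Hodge classes. We use quantum Riemann--Roch in the following form.

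\begin{theorem*}[\cite{CG}]
Up to a factor independent of $t$, the potential $Z_F^{\rm tw}$ equals $\widehat\Delta_F\cdot Z_F$, where $\widehat\Delta_F$ is the quantization of the symplectic transformation \eqref{Delta}.
\end{theorem*}

Let $\widehat L_m^F$ be the sum of $C_m^F$ and the quantization \eqref{quant} of $z^{-1}S_m^F$. Here $S_m^F$ is expanded at $z=0$, and the pairing is $(\cdot,\cdot)_F$.

\begin{lemma}\label{tw}
If $F$ satisfies the Virasoro conjecture, then
\[
\widehat L_m^F\cdot Z_F^{\rm tw}=0,\qquad[\widehat L_m^F,\widehat L_k^F]=(m-k)\widehat L_{m+k}^F.
\]
\end{lemma}

\begin{proof}
Quantization is a projective representation with a numerical cocycle \cite{Gi2}. Hence $\widehat{\mathcal L}^{\rm tw}_k=\widehat\Delta_F\widehat{\mathcal L}_k\widehat\Delta_F^{-1}$ is the quantization of $\Delta_F\ell_k\Delta_F^{-1}$ plus a constant independent of $Q$ and $\hbar$. These operators annihilate $Z_F^{\rm tw}$ and satisfy \eqref{EHXc}.

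In \cite{CG} the twisting class $\exp\sum s_j{\rm ch}_j$ has formal parameters, and we take one set of them for each weight of $N_F$. Each coefficient of the identities just obtained is a polynomial in the $s_j$ and $e^{\pm s_0/2}$. They can therefore be specialized to the inverse Euler class.

To find the constants, suppose that $(\widehat\ell+C)Z_F^{\rm tw}=0$ and take the coefficient of $Q^0\hbar^0t^0$ in $(Z_F^{\rm tw})^{-1}(\widehat\ell+C)Z_F^{\rm tw}$. There are no degree zero invariants in genus zero with one or two points. So only the product of $-z$ with the genus one part of $\mathcal J$ contributes, and
\begin{equation}\label{const}
C=\res_{z=0}\left\langle\frac{\ell\cdot z}{z-\psi}\right\rangle^{\rm tw}_{1,1,\beta=0}dz.
\end{equation}
The degree zero moduli space is $F\times\Mb_{1,1}$, and with $d=\dim F$ we have
\begin{equation}\label{genus1}
\left\langle\frac\gamma{z-\psi}\right\rangle^{\rm tw}_{1,1,\beta=0}=\frac1{24}\int_F\gamma\left(\frac{c_d(F)}{z^2}-\frac{c_{d-1}(F)+c_d(F)\sum_iw_i^{-1}}z\right).
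\end{equation}
In particular, the constant in $\widehat{\mathcal L}^{\rm tw}_k$ vanishes for large $k$. Now consider
\begin{equation}\label{sum}
\xi_F^m\sum_{k\ge0}\frac{m^k}{k!}\widehat{\mathcal L}^{\rm tw}_{k-1}.
\end{equation}
Only finitely many terms act non-trivially on a given polynomial. Only finitely many contribute to a given coefficient of the action on $Z_F^{\rm tw}$, since the $\psi$-classes of the twisted theory are nilpotent. Thus \eqref{sum} annihilates $Z_F^{\rm tw}$, and by \eqref{EHXc} these operators satisfy the stated commutation relations.

By Lemma \ref{key}, the operator \eqref{sum} is the quantization of $z^{-1}S_m^F$ plus a constant. From \eqref{K},
\[
z^{-1}S_m^F\cdot z=\xi_F^m\left(1+mc_1(F)+\frac{m(3-d)}2z+\dots\right),
\]
where the omitted terms have degree at least two, counting both the power of $z$ and $\mathsf p$. Indeed, the three factors $\Pi_m^F$, $a^{-a|w_F|/z}$ and $a^{(n-3)/2}$ contribute
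\[
\frac{m^2|w_F|+m(n-d)}2,\qquad-\frac{m^2|w_F|}2,\qquad-\frac{m(n-3)}2
\]
to the coefficient of $z$. By \eqref{const} and \eqref{genus1} the constant is $C_m^F$. So \eqref{sum} equals $\widehat L_m^F$.
\end{proof}

\subsection{Curves moved by the torus}

\begin{proposition}\label{origin}
If all components of $X^T$ satisfy the Virasoro conjecture, then
\[
\frac1{2\hbar^2}\res_{z=0}\{\mathcal J\otimes\mathcal J+\mathcal K\}_m\frac{dz}z+\sum_FQ^{m\sigma_F}C_m^F=0.
\]
\end{proposition}

\begin{proof}
The series $Z_X$ is a sum over $T$-fixed stable maps with possibly disconnected domain $C$. Let $C'$ be the union of the irreducible components mapped into $X^T$, and let $C''$ be the union of the others.

A finite cover of $T$ acts on $C$. It acts trivially on $C'$. Each component of $C''$ is a rational curve of positive degree with a non-trivial action, so it has at most two special points, and the cotangent weights there are non-zero. Hence the nodes in $C'\cap C''$ have non-zero smoothing weight and persist in families of fixed maps.

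Cut $C$ at these nodes. We obtain a stable map from $C'$ to $X^T$, and a fixed stable map from $C''$ with no component mapped into $X^T$. Let $E(u)$ be the generating series of the localization contributions of maps of the second kind, with insertions $u(\psi)$ and possibly disconnected domain. We do not need to compute it. All $\psi$-classes in $E$ are invertible, so $u$ may also contain negative powers of $\psi$.

By the normalization sequence, as in \cite{GP}, the contribution of $C$ factorizes into the twisted virtual class for $C'$, the contribution of $C''$, and the factor
\[
\sum_\nu\frac{\phi^\nu\otimes\phi_\nu}{-\psi'-\psi''}
\]
for each cut node. Here $\psi'$ is nilpotent and $\psi''$ is invertible. Let $\nabla_\gamma$ be the derivative with respect to $u$ in the direction $\gamma$, and put
\[
\varepsilon(z)=\sum_{j\ge0}\sum_\nu z^j\phi^\nu\,\nabla_{\phi_\nu(-\psi)^{-j-1}}.
\]
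On $C'$ a cut node acts as the insertion $\hbar^2\varepsilon(\psi')$. With $Z^{\rm tw}=\prod_FZ_F^{\rm tw}$ we get
\begin{equation}\label{glue}
Z_X(t)=\left.Z^{\rm tw}(t+\hbar^2\varepsilon)\,E(u)\right|_{u=t}.
\end{equation}
In a fixed degree, the number of components of $C''$ and the number of cut nodes are bounded. So each coefficient of \eqref{glue} is a finite sum.

Apply $\widehat f(z)$ to \eqref{glue}. The derivative acts either on $Z^{\rm tw}$ or on $E$. In the first case it gives a polynomial in $1/z$. In the second case it inserts $\phi_\nu/(-z-\psi'')$, which is regular at $z=0$, and the Taylor series of this term is exactly $\hbar^2\varepsilon(z)$. It combines with $t(z)$ to give the shifted argument $t+\hbar^2\varepsilon$. The components of $\varepsilon$ commute with each other, so the same applies to two fields. Thus the Laurent expansion of $\no{\widehat f(z_1)\otimes\widehat f(z_2)}Z_X$ at $z_1=z_2=0$ is
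\[
\left.\Bigl(\no{\widehat f(z_1)\otimes\widehat f(z_2)}Z^{\rm tw}\Bigr)(t+\hbar^2\varepsilon)\,E(u)\right|_{u=t}.
\]
Consequently the expression in the proposition, multiplied by $Z_X$, equals
\[
\left.\sum_FQ^{m\sigma_F}\bigl(\widehat L_m^F\cdot Z^{\rm tw}\bigr)(t+\hbar^2\varepsilon)\,E(u)\right|_{u=t}.
\]
It vanishes by Lemma \ref{tw}.
\end{proof}

\section{Shift operators and cancellation of poles}\label{S4}

The correlation functions also have poles at non-zero values of $z$, produced by covers of one-dimensional orbits. In this section we show that, inside $U_m$, they cancel in the sum over fixed components. This is the step which uses the factors $Q^{m\sigma_F}$.

\subsection{Correlation functions and the fundamental solution}

The fundamental solution of the small quantum differential equation is
\[
M(z)\gamma=\gamma+\sum_\nu\left\langle\gamma,\frac{\phi_\nu}{z-\psi}\right\rangle_{0,2}\phi^\nu.
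\]
Let $I=\sum_\nu\phi_\nu\otimes\phi^\nu$. The string and WDVV equations give the standard identities \cite{Gi1,Gi2}
\begin{equation}\label{unst}
-z+W_{0,1}(z)=-zM(-z)1,\qquad W_{0,2}(z_1,z_2)=\frac{I-\bigl(M(-z_1)\otimes M(-z_2)\bigr)I}{z_1+z_2}.
\end{equation}
The second one is equivalent to
\begin{equation}\label{tangent}
t(z)+\sum_\nu\left\langle\frac{\phi_\nu}{-z-\psi},t(\psi)\right\rangle_{0,2}\phi^\nu=M(-z)\,[M(z)^*t(z)]_+,
\end{equation}
where $[\,\cdot\,]_+$ is the polynomial part at infinity.

For $2g-2+k>0$ we have
\begin{equation}\label{KM}
W_{g,k}=\bigl(M(-z_1)\otimes\dots\otimes M(-z_k)\bigr)A_{g,k},\qquad
A_{g,k}\in\frac1{z_1\cdots z_k}H^{\otimes k}[z_1^{-1},\dots,z_k^{-1}][\![Q]\!].
\end{equation}
This is the descendant--ancestor relation of Kontsevich and Manin \cite{KM}, see also \cite{Gi2,CG}. It replaces each insertion $\gamma/(z-\psi)$ by $M(z)^*\gamma/(z-\bar\psi)$. The class $\bar\psi$ is pulled back from $\Mb_{g,k}$, so it is nilpotent in the equivariant theory as well.

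\subsection{Seidel space}

\begin{proposition}\label{seidel}
For $\gamma,\gamma'\in H$ the function $\{M(-z_1)\gamma\otimes M(-z_2)\gamma'\}_m$ is holomorphic on $U_m\setminus\{0\}$.
\end{proposition}

\begin{proof}
We first repeat the localization argument for shift operators from \cite[Section 3]{Ir}, keeping track of the denominators allowed by \eqref{hyp}. Then we undo the shift of $\lambda$.

Restore $\lambda$, and write $M_\tau(\lambda,z;Q)$ for the fundamental solution with additional insertions of a class $\tau$. Let $\widehat T=T\times\CC^*$ have equivariant parameters $\lambda$ and $z$. Let it act on $\PP^1$ with tangent weight $z$ at $0$, and on $\mathcal O(m)$ with weight $\lambda$ at $0$ and weight $\lambda'=\lambda-mz$ at $\infty$. Let $Y\to\PP^1$ and $\mathcal V\to\PP^1$ be the bundles with fibres $X$ and $V$ associated with $\mathcal O(m)$. The fibres $\iota_0,\iota_\infty:X\to Y$ carry the equivariant parameters $\lambda$ and $\lambda'$.

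For a formal variable $u$, consider the series $G(u)$ of genus zero $\widehat T$-equivariant invariants of $Y$ in the classes of degree one over $\PP^1$. We insert $\iota_{0*}\gamma$ and $\iota_{\infty*}\gamma'$ once each, and the class $-u\,\iota_{\infty*}c_1^T(X)/z$ any number $k$ of times, with the factor $1/k!$. We record degrees in $H_2^T(X,\ZZ)$. By the localization theorem, the insertions become equivariant classes on $Y$ after multiplication by powers of $\lambda$, $\lambda'$ and $z$.

A stable map of this kind projects to a section of $\mathcal V$, because the fibres of $\mathcal V$ are affine. This defines a morphism from the moduli space to $H^0(\PP^1,\mathcal V)$, which is proper by \eqref{hyp}. Push forward along it and localize on this vector space. We see that every coefficient of $G(u)$ is a polynomial in $\lambda$ and $z$, divided by powers of $\lambda$, $\lambda'$, $z$ and by the weights of $H^0(\PP^1,\mathcal V)$. These weights are
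\[
w\lambda-cz,\qquad0\le c\le mw,
\]
where $w\ne0$ is a weight of $V$. For $\lambda=1$ they do not vanish on $U_m$, and neither does $\lambda'=a$. Hence, for $\lambda=1$,
\begin{equation}\label{regular}
\text{each Taylor coefficient of $G(u)$ in $u$ is holomorphic on $U_m\setminus\{0\}$.}
\end{equation}

Now compute $G(u)$ by localization. A fixed map consists of a constant section through a point of some $F$, together with trees in the fibres over $0$ and $\infty$. The section has class $m\sigma_F$. Along it, the normal direction with Chern root $v_i$ is twisted by $\mathcal O(mw_i)$. For $mw_i\ge0$ its $H^0$ has weights $v_i-cz$ with $0\le c\le mw_i$. For $mw_i<0$ its $H^1$ has weights $v_i-cz$ with $mw_i<c<0$. So these normal directions contribute $\Pi_m^F/\Eu(N_F)$.

The two trees, with the smoothing factors $1/(\pm z-\psi)$, give the two fundamental solutions. The weights $\pm z$ from moving the attaching points cancel those from $\iota_0^*\iota_{0*}$ and $\iota_\infty^*\iota_{\infty*}$. Thus
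\begin{equation}\label{G}
G(u)=\sum_FQ^{m\sigma_F}\Bigl(M(z)\gamma,\ \Pi_m^F(z)\,M_{uc_1^T}(a,-z;Q)\gamma'\Bigr)_F.
\end{equation}

It remains to return from the parameter $a$ to $1$. The divisor equation and the dimension constraint give
\[
M_{uc_1^T}(\lambda,z;Q)=e^{uc_1^T/z}M_0(\lambda,z;Qe^{uc_1}),\qquad
M_0(a\lambda,az;Q)=a^{-\mathsf p}M_0(\lambda,z;Qa^{-c_1})a^{\mathsf p}.
\]
Here $Qe^{uc_1}$ stands for the substitution $Q^\beta\mapsto Q^\beta e^{uc_1(X)\cdot\beta}$. In the second formula we may use $\mathsf p$ for the degree, because the coefficients of $M$ are algebraic correspondences between fixed components and preserve $p-q$. Therefore the $F$-component of $M_{uc_1^T}(a,-z;Q)$ is that of
\begin{equation}\label{resc}
e^{-u\left(c_1(X)|_F+a|w_F|\right)/z}\,a^{-\mathsf p}\,M_0\bigl(1,-z/a;Qe^{uc_1}a^{-c_1}\bigr)\,a^{\mathsf p}.
\end{equation}

Fix a Novikov degree and a point $z_0\in U_m\setminus\{0\}$. By \eqref{G} and \eqref{resc}, for some $r$ the function $(z-z_0)^rG(u)$ is holomorphic for $z$ near $z_0$ and all $u\in\CC$. By \eqref{regular} its Taylor coefficients in $u$ are divisible by $(z-z_0)^r$. So $G(u)$ itself is holomorphic there, and we may substitute $u=\log a$. This restores the original $Q$ in \eqref{resc}. Comparing with \eqref{K}, we find
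\[
G(\log a)=a^{-\frac{n-1}2}\sum_FQ^{m\sigma_F}\Bigl(M(z)\gamma,\ K_m^F(z)M(-z/a)\,a^{\mathsf p}\gamma'\Bigr)_F.
\]
For $\gamma'$ of pure Hodge type, this is the function in the proposition times a power of $a$.
\end{proof}

\subsection{Virasoro constraints}

\begin{theorem}\label{T1}
Let $X$ be a smooth variety with a $\CC^*$-action satisfying \eqref{hyp}. Assume that the components of the fixed locus satisfy the Virasoro conjecture. Then
\[
\widehat L_m\cdot Z_X=0\qquad\text{for all }m\in\ZZ.
\]
As operators on polynomials in $t$, the $\widehat L_m$ satisfy
\[
[\widehat L_m,\widehat L_k]=(m-k)\widehat L_{m+k},\qquad m,k\in\ZZ.
\]
\end{theorem}

\begin{proof}
For $m=0$ the constraint is the string equation, see \eqref{string}. Let $m\ne0$. By \eqref{LZ} and Proposition \ref{origin}, it suffices to show that $\{\mathcal J\otimes\mathcal J+\mathcal K\}_m$ has no poles in $U_m\setminus\{0\}$.

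By \eqref{unst}, \eqref{tangent} and \eqref{KM}, the coefficients of $M(-z)^{-1}\mathcal J(z)$ are Laurent polynomials in $z$. By \eqref{KM}, the series $\mathcal K-\hbar^2W_{0,2}$ is likewise obtained by applying $M(-z_1)\otimes M(-z_2)$ to Laurent polynomials in $z_1$ and $z_2$. The functions $z_1=-z$ and $z_2=z/a$ are holomorphic and non-zero on $U_m\setminus\{0\}$. So Proposition \ref{seidel} applies to all these terms.

For the remaining term $W_{0,2}$ we use \eqref{unst}. Its denominator $z_1+z_2=mz^2/a$ does not vanish on $U_m\setminus\{0\}$. In the numerator, $\{I\}_m$ is holomorphic because the $K_m^F$ are, and the other term is covered by Proposition \ref{seidel}.

On polynomials we have $\widehat L_m=\sum_FQ^{m\sigma_F}\widehat L_m^F$, and operators for different $F$ commute. The commutation relations follow from Lemma \ref{tw}.
\end{proof}

Combining the theorem with \cite{Ko,OP,Gi2,Te,CGT}, we get an unconditional statement.

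\begin{corollary}
Let $X$ satisfy \eqref{hyp}. Suppose that each fixed component is a point, a curve, a variety with generically semisimple quantum cohomology, or a toric bundle over one of these in the sense of \cite{CGT}. Then $\widehat L_m\cdot Z_X=0$ for all $m\in\ZZ$.
\end{corollary}

\begin{remark}
For the trivial action, $\widehat L_m=Q^{m\sigma_X}\sum_{k\ge0}\frac{m^k}{k!}\widehat{\mathcal L}_{k-1}$. Each coefficient of $Q^{-m\sigma_X}\widehat L_m\cdot Z_X$ is then a polynomial in $m$, so the constraints are equivalent to the Virasoro conjecture for $X$.
\end{remark}

\begin{remark}
Suppose that \eqref{hyp} holds for a torus of higher rank. The invariants are then rational functions on its Lie algebra. Every cocharacter outside finitely many hyperplanes satisfies \eqref{hyp} and has the same fixed locus as the torus. Theorem \ref{T1} thus gives constraints on a Zariski dense set of values of the equivariant parameters.
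\end{remark}

\section{Topological recursion}\label{S5}

By Lemma \ref{tw}, the product $\prod_FZ_F^{\rm tw}$ solves the same equations as $Z_X$. So some genus zero input is needed to single out $Z_X$, as in the non-equivariant semisimple case \cite{DZ,Gi2}. In this section we show that $M(z)$ is enough.

Call a series $Z$ {\em admissible} if $\log Z$ has a genus expansion whose correlation functions with $k\ge1$ have the form \eqref{unst} and \eqref{KM}. Here $M$ is the fundamental solution of $X$, and the symmetric tensors $A_{g,k}$ are arbitrary.

\begin{theorem}\label{T2}
Let $X$ satisfy \eqref{hyp} and have isolated fixed points. Assume that an ample equivariant line bundle has pairwise distinct weights at these points. Then, up to a factor independent of $t$, the potential $Z_X$ is the only admissible solution of the equations $\widehat L_m\cdot Z=0$, $m\ge1$. These equations determine the $W_{g,k}$ recursively in $2g-2+k$.
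\end{theorem}

The assumptions hold, for example, for a generic one-parameter subgroup of the maximal torus acting on a smooth projective toric variety or on a flag variety $G/P$.

\begin{proof}
Suppose that two admissible solutions have different $W_{g,k}$ for some $k\ge1$, and choose $2g-2+k$ minimal. Consider the terms of \eqref{LZ} of order $\hbar^{2g-2}$ and of degree $k-1$ in $t$. They involve $W_{g-1,k+1}$ and products of terms of types $(g_1,k_1)$ and $(g_2,k_2)$, with $g_1+g_2=g$ and $k_1+k_2=k+1$. By minimality, all of these agree for the two solutions except the products of $W_{g,k}$ with $J(z)=-zM(-z)1$.

Take a monomial in $t$ at which the terms of type $(g,k)$ in $\mathcal J$ differ. Their difference is
\[
\delta(z)=M(-z)A(z),\qquad0\ne A\in z^{-1}H[z^{-1}][\![Q]\!].
\]
By Proposition \ref{seidel}, only the residue at the origin contributes to the difference of the two equations. There the terms $\delta\otimes J$ and $J\otimes\delta$ contribute equally, since $z^{-1}S_m^F$ is infinitesimally symplectic. By Lemma \ref{key} we obtain, for all $m\ge1$,
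\begin{equation}\label{sep}
\sum_FQ^{m\sigma_F}\xi_F^mP_F(m)=0,\qquad
P_F(m)=\res_{z=0}\bigl(\delta(-z),\Delta_Fe^{mD_F}\Delta_F^{-1}J(z)\bigr)_F\frac{dz}z.
\end{equation}
Each Novikov coefficient of $P_F$ is a polynomial in $m$.

We claim that all $P_F$ vanish. Measure degrees by the given line bundle, and let $h_F$ be its weight at $F$. If the claim fails, take the point $F$ with the smallest $h_F$ among those with $P_F\ne0$. Fix $\beta$. For large $m$, the monomial $Q^{m\sigma_F+\beta}$ has degree less than $mh_{F'}$ whenever $h_{F'}>h_F$. So only $F$ contributes to its coefficient in \eqref{sep}. Hence the coefficient of $Q^\beta$ in $P_F$ vanishes for all large $m$, and therefore identically. As $\beta$ is arbitrary, this is a contradiction.

Now choose $\beta$ of minimal degree such that the coefficient $A_\beta$ is non-zero. The coefficient of $Q^\beta m^j$ in $P_F$ gives
\[
\res_{z=0}\bigl(A_\beta(-z),\Delta_FD_F^j\Delta_F^{-1}z\bigr)_F\frac{dz}z=0,\qquad j\ge0.
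\]
For a point, $\Delta_F$ is an invertible power series and $D_Fz^i=(i+\frac12)z^{i+1}$. Hence
\[
\Delta_FD_F^j\Delta_F^{-1}z=\frac{(2j+1)!!}{2^j}z^{j+1}+O(z^{j+2}).
\]
So no component of $A_\beta$ can have a pole of order exactly $j+1$, for any $j\ge0$. This contradicts $A_\beta\ne0$.
\end{proof}

\section{Calabi--Yau reduction}\label{S6}

In this section $n$ is odd and $c_1^T(X)=0$. Then $c_1(X)|_F=0$ and $|w_F|=0$, so $K_m^F$ is a rational function. The integral \eqref{contour} becomes the sum of the residues on the segment.

The possible poles form a finite set which does not depend on the genus or the degree. Indeed, the cotangent weight at an end of a degree $d$ cover of an orbit is $\pm r/d$, where $r$ is the order of the stabilizer of the orbit. The number $r$ divides one of the normal weights at that end. Together with \eqref{K}, this shows that the poles on the segment lie in the set $\Sigma_m$ consisting of its endpoints and of its points $s$ with $ws\in\ZZ$ for some normal weight $w$.

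For an isolated fixed point let $\widehat f_F$ be the $F$-component of $\widehat f$, and introduce the current
\[
\widehat J_F(s)=s^{\frac{n-1}2}\prod_{i=1}^n\Gamma(-w_is)\;\widehat f_F(-1/s).
\]

\begin{corollary}\label{CY}
Let $X$ satisfy \eqref{hyp}, have odd dimension $n$ and isolated fixed points, and let $c_1^T(X)=0$. Then for every $m\in\ZZ$ the potential $Z_X$ is annihilated by
\[
\widehat L_m=\sum_FQ^{m\sigma_F}\left(\frac{(-1)^{\frac{n+1}2}}{2\hbar^2}\sum_{s_0\in\Sigma_m}\res_{s=s_0}\,\prod_{i=1}^n\frac{\sin\pi w_is}\pi\,\no{\widehat J_F(s)\widehat J_F(m-s)}ds+C_m^F\right),
\]
where $C_m^F=\prod_iw_i^{-mw_i}\left(\frac m{16}-\frac1{24}\sum_iw_i^{-1}\right)$.
\end{corollary}

\begin{proof}
Since $|w_F|=0$, we have $\Pi_m^F=\prod_i\Gamma(w_i(s-m))/\Gamma(w_is)$. Also $a=-(m-s)/s$ and $z/a=-1/(m-s)$. The reflection formula $1/\Gamma(y)=-y\,\Gamma(-y)\sin(\pi y)/\pi$ gives
\[
\frac{K_m^F}{s\Eu(N_F)}=(-1)^{\frac{n+1}2}\bigl(s(m-s)\bigr)^{\frac{n-1}2}\prod_i\Gamma(-w_is)\,\Gamma(-w_i(m-s))\,\frac{\sin\pi w_is}\pi.
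\]
Substitute this into \eqref{contour} and apply Theorem \ref{T1}.
\end{proof}

Take $X=\CC^3$ with $w_1+w_2+w_3=0$. Up to a rescaling of $\hbar$ and $t$, the potential is the generating function of triple Hodge integrals of \cite{A}, with $p=1/w_1$ and $q=1/w_2$. There are no poles in $U_m\setminus\{0\}$, and up to the factor $Q^{m\sigma_F}$ the operator $\widehat L_m$ is the combination \eqref{sum}. For $m\ge0$ these are, up to normalization, the constraints of \cite{DLYZ,LYZZ}. Corollary \ref{CY} says that for a general Calabi--Yau threefold with isolated fixed points one simply adds these operators over the fixed points, with coefficients $Q^{m\sigma_F}$.

\appendix
\section{The projective line}\label{AA}

Let $X=\PP^1$, with weight $1$ at $0$ and weight $-1$ at $\infty$. Then $Q^{\sigma_0}=Q\,Q^{\sigma_\infty}$. Omit the common factor $Q^{\sigma_\infty}$ and put $\widehat g_F(s)=\widehat f_F(-1/s)$. The first new operator is
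\begin{multline*}
\widehat L_1=\frac1{2\hbar^2}\oint\frac{ds}{2\pi i}\left(Q\frac{s^{s-1}}{(s-1)^s}\no{\widehat g_0(s)\widehat g_0(1-s)}+\frac{(s-1)^{s-1}}{s^s}\no{\widehat g_\infty(s)\widehat g_\infty(1-s)}\right)\\
+\frac{eQ}{48}-\frac5{48e}.
\end{multline*}

We check two coefficients at $t=0$. In genus zero the fields are replaced by the components of the $J$-function \cite{Gi1},
\begin{equation}\label{JP1}
j_0(s)=\sum_{d\ge0}\frac{Q^ds^{2d-1}}{d!\prod_{k=1}^d(k+s)},\qquad
j_\infty(s)=\sum_{d\ge0}\frac{Q^ds^{2d-1}}{d!\prod_{k=1}^d(k-s)}.
\end{equation}
At order $Q^2$ both terms of the integrand have a pole at $s=2$. The residues are $1$ and $-1$, so they cancel, as Proposition \ref{seidel} predicts.

For the genus one check, the components at $\infty$ of the relevant correlation functions, with $z_i=-1/s_i$, are
\[
W_{1,1}=-\frac{s^2+s}{24}+Q\frac{s^3}{24}+O(Q^2),\qquad W_{0,2}=Qs_1s_2+O(Q^2).
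\]
At order $\hbar^0Q$ the first term of $\widehat L_1$ cancels the constant $eQ/48$. With $P=s(1-s)$, the second term gives
\[
\frac12\oint\frac{ds}{2\pi i}\frac{(s-1)^{s-1}}{s^s}\left(P-\frac5{24}+\frac1{24P}\right)=\frac1{2e}\left(\frac14-\frac1{24}-\frac5{24}\right)=0.
\]
Here we used $P=\frac14-y^2$ and $(s-1)^{s-1}s^{-s}=\frac1{ey}\bigl(1+\frac1{24y^2}+\dots\bigr)$ for large $y=s-\frac12$.

Finally, we show that constraints of the usual differential type do not exist in this example.

\begin{proposition}\label{nogo}
Let $\ell=\sum_{j=0}^rA_j(z)\p_z^j$, with $A_j\in\End(H)[z,z^{-1}][\![Q]\!]$, be infinitesimally symplectic. Suppose that $\widehat\ell\cdot Z_{\PP^1}=CZ_{\PP^1}$ with $C$ independent of $t$. Then $A_j=0$ for all $j\ge1$.
\end{proposition}

\begin{proof}
Let $J(z)=-zM(-z)1$, and let $\mathcal T\subset H(\!(z^{-1})\!)[\![Q]\!]$ be the space of vectors \eqref{tangent}. It is the graph of a symmetric form on $H[z][\![Q]\!]$, so it equals its own symplectic orthogonal. The part of the equation of order $\hbar^{-2}$ which is linear in $t$ says that $\ell J$ is orthogonal to $\mathcal T$. Hence $\ell J\in\mathcal T$.

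Fixed covers of $\PP^1$ are rigid, so their $\psi$-classes are numbers. Therefore the elements of $\mathcal T$ have at most simple poles away from $z=0$.

By \eqref{JP1}, for each $d\ge1$ the function $J$ has a simple pole at $z=1/d$. Its residue is a non-zero multiple of the basis vector $1_0$ supported at $0$. If $r\ge1$, the pole of order $r+1$ in $\ell J$ must vanish, which gives $A_r(1/d)1_0=0$. Each Novikov coefficient of $A_r$ is a Laurent polynomial, so $A_r1_0=0$. The poles at $z=-1/d$ give $A_r1_\infty=0$ in the same way. Thus $A_r=0$, and we conclude by induction on $r$.
\end{proof}

\end{document}
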